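# Resolution Proofs for Formulas of Small Incidence Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unsatisfiable formulas of small primal treewidth have short resolution refutations, and dependency treewidth carries this guarantee over to quantified Boolean formulas (QBF). For the more general incidence treewidth, the existence of refutations of fixed-parameter length has remained open even without quantifiers.

We settle this question. Every unsatisfiable CNF formula of size $n$ and incidence treewidth $k$ has a resolution refutation of length $2^{2^{O(k)}}n^{1+\varepsilon}$, for any fixed $\varepsilon>0$. We also prove, unconditionally, that the double-exponential dependence on $k$ is necessary. In particular, polynomial length is guaranteed exactly when $k=O(\log\log n)$. The upper bound extends to Q-resolution for an incidence version of dependency treewidth.

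## 1 Introduction

Resolution is the proof system behind clause-learning SAT solvers, and the length of a shortest refutation bounds their running time from below. It is therefore important to know which structural properties of a formula guarantee a short refutation. The classical example is the treewidth of the primal graph, in which two variables are adjacent if they share a clause. An unsatisfiable formula of size $n$ and primal treewidth $k$ has a refutation of length $2^{O(k)}n$ [1, 16]. Eiben, Ganian and Ordyniak [9] introduced dependency treewidth and used it to prove the same bound for QBF.

A single long clause makes both parameters large. The standard remedy is *incidence treewidth*, the treewidth of the bipartite graph that joins each clause to its variables. Dynamic programming still decides satisfiability in time $2^{O(k)}n^{O(1)}$ under this parameter [17], but it does not produce a resolution proof. Whether refutations of length $f(k)\,n^{O(1)}$ exist for any function $f$ is a well-known open problem (see [7]). They were known to exist for incidence pathwidth [12] and for one-sided decompositions [7]. The best general bound we know of is $n^{O(k)}$.

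We show that such refutations exist, and we determine the growth of $f$. Let $L(n,k)$ be the largest length of a shortest refutation among unsatisfiable formulas of size at most $n$ and incidence treewidth at most $k$. We prove the following.

1. For every fixed $\varepsilon>0$ we have $L(n,k)\le 2^{2^{O(k)}}n^{1+\varepsilon}$, and a fixed-parameter algorithm finds such a refutation.
2. Every bound of the form $L(n,k)\le f(k)\,n^{O(1)}$ has $f(k)\ge 2^{2^{\Omega(k)}}$.
3. For $1\le k\le(\log n)^{1/5}$,
$$L(n,k)=n^{\Theta(1+k/\log\log n)}.$$

Thus resolution has polynomial proofs up to incidence treewidth $O(\log\log n)$ and no further, although satisfiability can be decided in polynomial time up to $O(\log n)$. We also extend the first result to QBF, under a parameter that never exceeds dependency treewidth by more than one and can be arbitrarily smaller.

Both bounds come from one asymmetry. A resolution proof can cheaply remember that part of a clause is false. To remember that it is true, the proof must name a true literal, and doing so for $k$ clauses takes up to $n^k$ cases. Our upper bound names a subtree of the decomposition in place of a literal. The $k$ subtrees are taken at geometrically increasing depths, so that each recursive call descends far enough to pay for the information kept during it. The lower bound shows that this geometric growth cannot be avoided.

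Section 2 fixes notation. Section 3 proves the upper bounds and compares them with earlier work. Sections 4 and 5 prove the lower bound, and Section 6 lists some remaining questions.

## 2 Preliminaries

Logarithms are binary, and $[m]=\{1,\dots,m\}$.

### 2.1 Formulas and Treewidth

A clause is a set of literals with no complementary pair, and a formula is a set of clauses. Its *size* is the number of clauses plus the number of literal occurrences.

**Tree decompositions.** A tree decomposition of a graph assigns a *bag* of vertices to each node of a tree. Every edge must lie in a bag, and the bags containing any one vertex must form a nonempty subtree. The width is the largest bag size minus one, and treewidth is the least possible width.

**Proposition 1 ([5, 6]).** *Given an $n$-vertex graph of treewidth at most $k$, one can compute in time $2^{k^{O(1)}}n^{O(1)}$ a rooted binary tree decomposition of width at most $3k+2$ with $O(n)$ nodes and height $O(\log n)$.*

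**Elimination orderings.** To eliminate a vertex, make its remaining neighbors a clique and delete it. The width of an elimination ordering is the largest number of remaining neighbors encountered. The original graph together with all added edges is the *fill-in graph*. Its treewidth is at most the width of the ordering.

### 2.2 Resolution

Resolution derives $C\cup D$ from $C\cup\{x\}$ and $D\cup\{\bar x\}$. A refutation is a derivation of the empty clause, and its *length* is its number of clauses.

We use the description of refutations as games [15]. A *strategy* for $F$ is a finite acyclic digraph whose nodes are labeled by partial assignments, called *records*, such that:

- there is one source, and its record is empty;
- the record of every sink falsifies a clause of $F$;
- every other node, with record $\alpha$, *queries* a variable $x$ not assigned by $\alpha$, and for each answer $b\in\{0,1\}$ has a successor whose record is contained in $\alpha\cup\{x\mapsto b\}$.

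**Proposition 2.** *$F$ has a refutation of length at most $S$ if and only if it has a strategy with at most $S$ nodes.*

*Proof.* Negating the clauses of a refutation gives a strategy. Conversely, work backwards from the sinks and derive at each node a clause falsified by its record. If the clause of one successor avoids the queried variable, reuse it. Otherwise resolve the two clauses. ∎

### 2.3 Layouts

A *layout* of $F$ is a rooted tree in which every inner node has two children and the leaves are the variables of $F$. Let $V_t$ be the set of variables below a node $t$. Let $I_t$ be the set of clauses with all variables in $V_t$, and let $\partial t$ be the set of clauses with variables both inside and outside $V_t$. The *congestion* is $\max_t|\partial t|$.

**Lemma 3.** *Let $F$ be unsatisfiable, of size $n$ and incidence treewidth at most $k\ge1$. There is an unsatisfiable formula $F'$ with $O(kn)$ variables and a layout of congestion at most $18(k+1)$ and height $O(\log n)$. Every strategy for $F'$ yields a strategy for $F$ with no more nodes.*

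*Proof.* Take the decomposition from Proposition 1. Create a copy $x_t$ of each variable $x$ for each node $t$ whose bag contains it. For copies at adjacent nodes, add two clauses expressing their equivalence. Replace each occurrence of $x$ in a clause $C$ by a copy $x_t$ such that the bag of $t$ contains both $x$ and $C$. The resulting formula $F'$ is unsatisfiable.

Build the layout bottom-up. At node $t$, form a balanced tree on the copies $x_t$ and join it to the layouts of the children of $t$, omitting empty parts. The height is $O(\log n)$. A clause crossing one of the new layout nodes either comes from a clause in the bag of $t$, or belongs to an equivalence on one of the at most three edges at $t$. There are at most $6(3k+3)$ such clauses.

To simulate a strategy for $F'$, answer a query to $x_t$ with the value of another recorded copy of $x$ if there is one, and query $x$ otherwise. Recorded copies always agree, so the play ends by falsifying a clause of $F$. ∎

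## 3 Small Proofs from Incidence Treewidth

### 3.1 Using Incidence Treewidth

**Theorem 4.** *Fix $\varepsilon>0$. Every unsatisfiable formula of size $n$ and incidence treewidth at most $k$ has a refutation of length $2^{2^{O(k)}}n^{1+\varepsilon}$, computable in time $2^{2^{O(k)}}n^{O(1)}$. Moreover, $L(n,k)\le n^{O(1+k/\log\log n)}$ for $k\le(\log n)^{1/5}$.*

The theorem follows from a statement about layouts.

**Lemma 5.** *Let $F$ be unsatisfiable, with $m$ variables and a layout of height $\Delta$ and congestion at most $c\ge1$. For every $0<\delta\le c$, there is a strategy for $F$ whose number of nodes is at most*
$$m\,(\Delta+1)\,2^{\delta\Delta}\cdot 2^{O(c^4(1+1/\delta)^c)}.$$

*Proof.* We may assume that $m\ge2$ and that $F$ has no empty clause.

Call $M\subseteq\partial t$ *feasible at $t$* if some assignment of $V_t$ satisfies all clauses of $I_t\cup M$. Say that a clause is *false on $t$* if the current record falsifies all its literals over $V_t$. A *summary* of $t$ is a feasible set $M$ such that every clause in $\partial t\setminus M$ is false on $t$. To *keep* a summary means to retain these false literals in the record. The assignment that shows $M$ to be feasible is not recorded and need not agree with the record.

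Define
$$b_1=0,\qquad d_i=\lceil (b_i+1)/\delta\rceil,\qquad b_{i+1}=b_i+d_i+c+2,$$
and put $D=d_c$. The $d_i$ are positive and nondecreasing. Since $b_{i+1}+1\le(1+1/\delta)(b_i+1)+c+3$, we have $D\le b_{c+1}=O(c^2(1+1/\delta)^c)$.

Let $P_i(t)$ consist of the descendants of $t$ at distance $d_i$, together with the leaves below $t$ at smaller distance. These at most $2^{d_i}$ nodes partition $V_t$. We describe the strategy by two procedures.

**Summarize$(t)$.** If $t$ is a leaf, query its variable unless it is recorded. Halt if a clause of $I_t$ is falsified. Otherwise return the set of clauses in $\partial t$ that the value satisfies.

If $t$ is an inner node, list $\partial t$ as $C_1,C_2,\dots$ and start with an empty list of *witnesses*. A witness is a pair $(s,M)$, where $M$ is a kept summary of a descendant $s$. A clause is *covered* if it belongs to the set $M$ of some witness.

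For $i=1,\dots,|\partial t|$, run *phase $i$* as follows. If $C_i$ is covered, do nothing. Otherwise go from left to right through the nodes $s\in P_i(t)$ that are not at or below a witness, and compute $M=\text{Summarize}(s)$.

- If $C_i\in M$, add the witness $(s,M)$ and end the phase.
- If $C_i\notin M$, retain from this summary only that $C_i$ is false on $s$.

A clause of $\partial t$ belongs to no $I_s$ with $s$ below $t$, so it is false on $s$ whenever a summary of $s$ omits it. Hence $C_i$ is covered or false on $t$ after phase $i$. Between phases we retain only the witnesses and the fact that the processed uncovered clauses are false on $t$. Since the $d_i$ are nondecreasing, the witnesses have disjoint subtrees.

After the last phase, let $W$ be the set of covered clauses in $\partial t$. If $W$ is feasible at $t$, then it is a summary, and we return it and discard the witnesses. Otherwise we **abandon all pending calls**, keep only the witnesses of this call, and run Finish at $t$.

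**Finish at $t$.** Let $U$ consist of $t$ and all nodes strictly between $t$ and a witness. Let $P$ be the set of nodes outside $U$ whose parent is in $U$. Then $P$ contains the witness nodes, partitions $V_t$, and has at most $cD+1$ elements. Summarize the other nodes of $P$ from left to right, keep all the summaries, and halt.

The strategy begins with Finish at the root, with no witnesses and $W=\emptyset$. This set is infeasible because $F$ is unsatisfiable.

*Correctness.* Suppose that Finish completes with summaries $M_s$ for $s\in P$. For each $s$, choose an assignment of $V_s$ that satisfies $I_s\cup M_s$. Their union satisfies $W$. As $W$ is infeasible, the union falsifies some $C\in I_t$. This clause lies in no $I_s$ and no $M_s$, so it is false on every $s\in P$. The record therefore falsifies $C$.

A run of Finish can only be abandoned for another run at a strictly deeper node. Hence the program halts on every sequence of answers.

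*Number of nodes.* At a query, the program's configuration consists of:

- the node, the witnesses and the summaries of the current run of Finish;
- for each pending call of Summarize, its node, phase, witnesses and current callee.

The configuration determines the record and the future behavior of the program. Between queries, information is only discarded. So the reachable configurations, with at most two sinks added for each, form a strategy. It is acyclic because the program always halts.

Fix the queried leaf $\ell$. Each phase $j$ contributes no witness or one of at most $2^{d_j+c}$ witnesses. A call at a given node that is waiting in phase $i$ therefore has at most
$$\prod_{j<i}2^{d_j+c+1}=2^{b_i-i+1}\le 2^{\delta d_i-i}$$
possible witness lists. Its callee is the unique node of $P_i(t)$ on the path to $\ell$.

Let $Q_j$ count the stacks of calls that start at the ancestor at distance $j$ from $\ell$ and end at $\ell$. Then $Q_0=1$, and induction gives
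$$Q_j\le\sum_{i=1}^{c}2^{\delta d_i-i}\,Q_{\max(j-d_i,0)}\le\sum_{i=1}^{c}2^{\delta d_i-i}\,2^{\delta(j-d_i+D)}\le 2^{\delta(j+D)}.$$
When $j\le d_i$, the middle step uses $Q_0=1$ and $d_i\le D$.

The node of Finish is an ancestor of $\ell$, which leaves at most $\Delta+1$ choices. Its witnesses and summaries can be chosen in $2^{O(c^2D)}$ ways. Multiplying these bounds and summing over $\ell$ proves the lemma. ∎

*Proof of Theorem 4.* Apply Lemmas 3 and 5 with $c=18(k+1)$ and $\Delta=O(\log n)$. A sufficiently small constant $\delta$ gives the first bound.

For the second bound, let $n$ be large and take $\delta=10c/\log\log n$. Then $(1+1/\delta)^c\le e^{c/\delta}\le(\log n)^{1/5}$. The last factor in Lemma 5 is therefore $n^{O(1)}$, while $2^{\delta\Delta}=n^{O(k/\log\log n)}$.

Finally, the feasible sets can be computed bottom-up. If $t$ has children $s$ and $s'$, then $M\subseteq\partial t$ is feasible exactly when $M\cup(I_t\setminus(I_s\cup I_{s'}))$ is contained in the union of a feasible set at $s$ and one at $s'$. We can then generate all reachable configurations and apply Proposition 2. ∎

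### 3.2 Quantified Boolean Formulas

Q-resolution [13] resolves on existential variables. It may also delete a universal literal from a clause that contains no later existential variable. A *dependency poset* [9] is a partial order on the variables, consistent with the prefix, such that reordering the prefix along any linear extension preserves the truth value.

Call an elimination ordering of the incidence graph *admissible* for a dependency poset if:

1. the variables, in reverse order of elimination, form a linear extension of the poset;
2. when a universal variable is eliminated, all its remaining neighbors are variables.

As in [9], we refute the formula whose prefix is the linear extension in condition 1.

**Theorem 6.** *Fix $\varepsilon>0$. Given a QBF of size $n$ with an admissible ordering of width $k$, one can decide it in time $2^{2^{O(k)}}n^{O(1)}$. If it is false, one also obtains a Q-resolution refutation of length $2^{2^{O(k)}}n^{1+\varepsilon}$.*

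*Proof.* For a universal variable $x$, let $U(x)$ be its component in the subgraph induced by $x$ and the vertices eliminated before it. The neighborhood $N(x)$ of $U(x)$ is the set of remaining neighbors of $x$ at its elimination. It consists of at most $k$ variables, which precede $x$ in the prefix and form a clique of the fill-in graph.

Process the universal variables in elimination order. At $x$, let $F_x$ consist of the surviving original clauses in $U(x)$ and the surviving clauses produced for other universal variables in $U(x)$. We will replace $F_x$ by clauses over $N(x)$.

Every current clause with a variable in $U(x)$ belongs to $F_x$. For an original clause, this follows from condition 2. A clause produced for $x'$ can have such a variable only if $N(x')$ meets $U(x)$, and then $U(x')\subseteq U(x)$. Apart from $x$ and $N(x)$, the variables of $F_x$ form a set $Z\subseteq U(x)$ of existential variables, since the other universal variables of $U(x)$ have been removed.

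Consider each assignment $\beta$ of $N(x)\cup\{x\}$ under which $F_x$ is unsatisfiable. The restricted formula has incidence treewidth at most $k$, because every produced clause is attached to a clique of size at most $k$ in the fill-in graph. Refute it by Theorem 4 and restore the literals falsified by $\beta$. This derives a clause falsified by $\beta$, with all pivots in $Z$. Delete $x$ from this clause.

The conjunction of the resulting clauses is equivalent to $\forall x\exists Z\,F_x$. Since $x$ and $Z$ occur nowhere else, replacing $F_x$ by them preserves the truth value. At the end only existential variables remain, and we decide the formula and apply Theorem 4 once more if it is unsatisfiable. Each clause belongs to at most one $F_x$, so these formulas have total size $2^{O(k)}n$. The bounds follow. ∎

### 3.3 A Comparison with Earlier Parameters

Imanishi [12] obtained refutations of length $2^{O(p)}n^{O(1)}$ for incidence pathwidth $p$. Since $p=O(k\log n)$, this gives the bound $n^{O(k)}$. Calì and Razgon [7] treated decompositions in which each clause occupies a single downward path, up to a bounded number of exceptions. Recording only the falsified parts of clauses is the idea we take from these works. The new ingredients are summaries used as witnesses and their increasing depths.

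Dependency treewidth [9] is the least width of an elimination ordering of the primal graph that satisfies condition 1. Such an ordering of width $k$ gives an admissible ordering of width at most $k+1$: eliminate all clause vertices first. In the other direction, one long clause of existential variables has an admissible ordering of width one, while its primal graph is a clique. The same example has large bilateral treewidth [11], a recent generalization of dependency treewidth that is also defined on the primal graph.

Condition 2 cannot be dropped. Consider the equality formulas
$$\exists x_1\dots x_m\,\forall u_1\dots u_m\,\exists t_1\dots t_m\;(t_1\vee\dots\vee t_m)\wedge\bigwedge_{i}(x_i\vee u_i\vee\bar t_i)\wedge(\bar x_i\vee\bar u_i\vee\bar t_i).$$
They need Q-resolution refutations of length $2^{\Omega(m)}$ [4]. Yet eliminating the short clauses, then the variables from right to left, and then the long clause has width three. See [10] for algorithmic lower bounds on QBF with simple incidence graphs.

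## 4 Formulas That Force Heavy Records

We now turn to the lower bound. Throughout, $r$ is a power of two and $h$ is an integer with
$$r\le h\qquad\text{and}\qquad\log(2h)\le r/16.$$
In particular, $r\ge128$.

**Theorem 7.** *There is an absolute constant $C$ such that, for all such $r$ and $h$, some unsatisfiable formula $F_{r,h}$ of size at most $r^{Ch}$ and incidence treewidth at most $Cr$ requires refutations of length at least*
$$r^{\,rh/(32\log(2h))}.$$

This section constructs an auxiliary formula $G$ and shows that every strategy for it reaches a record of large *weight*. Section 5 converts weight into length.

### 4.1 Gates and Networks

Let $\Sigma=\{0,\dots,3r\}\cup\{\bot\}$. Choose sets $S_v\subseteq[32r]$ for $v\in\Sigma$ such that $|S_w\setminus S_v|=8r$ whenever $v\ne w$. The supports of distinct nonzero linear forms on $\mathbb F_2^{\log(32r)}$ have this property.

A *gate* has at most five *terminals* and a nonempty set of *states*. A state gives each terminal a value in $\Sigma$. Terminals have *ports* and are of two kinds.

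- A *wide* terminal has $32r$ ports and tolerance $3r$. It is positive or negative. The value $v$ *frees* the ports in $S_v$ if the terminal is positive, and those outside $S_v$ if it is negative.
- A *narrow* terminal has one port and tolerance $0$. Only the value $1$ frees this port.

A set $A$ of ports *fits* a state if, at each terminal, the number of ports of $A$ that are not freed is at most the tolerance. Subsets of a fitting set also fit.

A *wire* joins a positive terminal of one gate to a negative terminal of another. A *solution* of a network of gates chooses a state for each gate so that the two ends of every wire have the same value.

We associate a network with each gate $g$. List the ports of $g$ as $p_1,\dots,p_M$, terminal by terminal. The network has the following gates.

- For $j\in[M]$ there is a *holder* $H_j$. It has two wide terminals and a narrow terminal whose port is $p_j$. Its states are $(0,0,0)$ and $(1,1,1)$.
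- For $i\in\{1,2\}$, *row $i$* consists of a *center* $Z_i$ and *checkers* $K_{i,1},\dots,K_{i,M}$. The center has one wide terminal for each terminal of $g$, and the same states as $g$.

The wires are as follows, with signs chosen arbitrarily.

- A *report wire* joins $H_j$ to $K_{i,j}$, for each $i$ and $j$.
- For each terminal of $g$ and each row $i$, a path of *value wires* starts at the corresponding terminal of $Z_i$ and visits the checkers of that row for the ports of that terminal.
- A *count wire* leads from $K_{i,j}$ to $K_{i,j+1}$.
- A *switch wire* joins $K_{1,1}$ to $K_{2,1}$.

Thus a checker has at most five terminals. Its states are given by the following conditions. The report wire of $K_{i,j}$ carries a bit $\beta$, and its value wires carry a common value $v$. Let $t$ be its incoming count. For $j=1$, the switch must carry $1$ or $2$, and we put $t=0$ if it carries $i$ and $t=\bot$ otherwise.

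If $t=\bot$, the outgoing count is $\bot$. Otherwise let $t'=t+1$ if $\beta=1$ and $v$ does not free $p_j$, and let $t'=t$ in the remaining cases. We require that $t'$ be at most the tolerance of the terminal containing $p_j$. The outgoing count is $0$ if $p_j$ is the last port of that terminal, and $t'$ otherwise. For $j=M$ there is no outgoing count.

We say that $H_j$ and $K_{i,j}$ *watch* $p_j$. Fix a state $\sigma^0$ of $g$. For a bit $\beta$, define the *idle state with bit $\beta$* of each gate of the network:

- for a holder it is $(\beta,\beta,\beta)$;
- for a center it is $\sigma^0$, regardless of $\beta$;
- for $K_{i,j}$ it has report $\beta$, the value given by $\sigma^0$, $\bot$ on the count wires, and $3-i$ on the switch if $j=1$.

**Lemma 8.**

*(a) In every solution, the ports whose holders have value $1$ form a set that fits some state of $g$.*

*(b) Let $A$ fit a state of $g$, and let $c$ be a gate of the network. There is a solution in which the holders with value $1$ are exactly those of $A$, and $c$ is idle. If $c$ watches a port, its bit indicates whether that port is in $A$.*

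*Proof.* (a) If the switch carries $i$, then row $i$ verifies that the set fits the state of $Z_i$.

(b) Set the holders according to $A$ and point the switch to a row that does not contain $c$. Give this row the state that $A$ fits and the correct counts. Make the other row idle. ∎

### 4.2 The Auxiliary Formula

Build a tree $T$ as follows. The root has two children. Each is a gate with one wide terminal and one state, of value $0$ and $1$ respectively, and they are joined by a wire. Then, $h$ times, give every current leaf the gates of its network as children. The gates now have heights from $0$ to $h$. The root is not a gate.

The variables of $G$ are the ports of all wide terminals. The gate with that terminal is the *origin* of the variable. Through the holders, each variable is a port of every gate on a path from its origin down to a unique leaf, which we call *its leaf*. There are two kinds of clauses.

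- For each wire and each $j\in[32r]$, there is a clause $x\vee x'$ on the $j$-th ports of its two ends. We call $x$ and $x'$ *partners*. The common parent of their origins *owns* the clause and both variables.
- For each leaf and each set $A$ of its ports that fits no state, there is a clause $\bigvee_{x\in A}\bar x$.

**Lemma 9.** *$G$ is unsatisfiable.*

*Proof.* Take a satisfying assignment. Suppose that the true ports of two gates joined by a wire fit states with value $v$ at the positive end and $w$ at the negative end. For $j\in S_w\setminus S_v$, neither of the $j$-th ports is freed, but one of them is true. Hence $|S_w\setminus S_v|\le6r$, and so $v=w$.

The true ports of every leaf fit a state. If this holds for all children of a gate, their states form a solution by the preceding paragraph. Lemma 8(a) then shows that it holds for the gate too. By induction it holds for both children of the root, whose states disagree on their wire. This is a contradiction. ∎

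Put $\lambda=\log r$. Let $\lambda_g=r$ for a leaf $g$, and $\lambda_g=\lambda$ for every other gate. Given a record, each variable with value $1$ *marks* its leaf, and each variable with value $0$ marks its owner. A node is *touched* if its subtree contains a marked node.

The *weight* $w(g)$ of a gate is the sum of $\lambda_u$ over the touched gates $u$ in its subtree, plus the number of variables with value $0$ whose origin lies in that subtree. The weight of the record is the sum of the weights of the root's two children. Note that $w(g)$ is at least the sum of the weights of the children of $g$. Also, the parent of a gate of positive weight is touched.

### 4.3 The Adversary

We now describe how to answer the queries of a strategy for $G$. The adversary maintains a set of *frozen* gates, initially empty. Each frozen gate $g$ has a *plan*, fixed for as long as $g$ stays frozen. It consists of a state $\sigma_g$ and a set $A_g$ of ports that fits this state. If $g$ is not a leaf, the plan also includes a solution of its network whose holders indicate $A_g$.

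A variable is *closed* if its origin $g$ is frozen and it lies outside $A_g$. Otherwise it is *open*. A query to $x$ is handled in four steps.

1. Temporarily mark the leaf of $x$. Going upwards from it, freeze each unfrozen gate that is a leaf, has at least $2r$ touched children, or has at least two frozen children. If a child of the root freezes, *resign*.
2. Going downwards, give each newly frozen gate a plan, as described below.
3. Answer $1$ if $x$ is open, and $0$ otherwise.
4. Move to the strategy's next record and remove the temporary mark. Unfreeze every gate of weight less than $r$.

In step 2, the state $\sigma_g$ is taken from the parent's solution if the parent is frozen. Otherwise it is the idle state whose bit indicates whether the watched port is open.

Let $c$ be the child of $g$ that was frozen before this query, if there is one. If $g$ has a narrow terminal, put its port in $A_g$ exactly when it is open. At the wide terminals, put in $A_g$:

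- the ports freed by $\sigma_g$;
- the ports whose holders are touched;
- the port watched by $c$, if any;
- the ports whose partners have value $0$ in the record.

If $g$ is not a leaf, obtain its solution from Lemma 8(b), with $c$ idle if it exists.

**Lemma 10.** *These steps can always be carried out, and no clause of $G$ is falsified before the adversary resigns.*

*Proof.* The following properties hold after step 1 and after step 4, directly from the rules.

**(F)** A frozen gate has weight at least $r$, and a marked leaf is frozen. An unfrozen gate has fewer than $2r$ touched children and at most one frozen child. It is the origin of fewer than $r$ variables with value $0$.

The last property holds initially and whenever a gate is unfrozen. It persists because only variables with a frozen origin receive the answer $0$.

We show by induction that the following also hold after steps 2 and 4.

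**(P1)** For frozen $g$, the set $A_g$ is the set of open ports of $g$.

**(P2)** The state of a frozen gate agrees with its parent's solution if the parent is frozen. Otherwise it is idle, and its bit indicates whether the watched port is open.

**(P3)** Every variable with value $1$ is open.

*Changes of status.* A variable $x$ changes between open and closed only when its origin $o$ is frozen or unfrozen. When $o$ is unfrozen, so are all its descendants. When $o$ freezes, $x$ stays open if its holder is touched or was already frozen.

Consequently, $x$ keeps its status while a proper descendant of $o$ with port $x$ is frozen or has a frozen child. Indeed, in either case the holder of $x$ among the children of $o$ is frozen or touched. This preserves (P1) for existing plans, and (P2) under unfrozen parents. If $x$ has value $1$, then its holder is touched, or else $o$ is a leaf that is already frozen. This preserves (P3).

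*New plans.* Let $g$ be newly frozen. We check that $A_g$ fits $\sigma_g$. If $g$ has a narrow terminal, then $g$ is a holder. Its value is $1$ exactly when the port is open, by the choice of idle state or by (P1) for its parent.

Now consider a wide terminal, wired to a sibling $g'$. Touched holders contribute at most $2r$ ports, and $c$ contributes at most one. It remains to show that fewer than $r$ unfreed ports have a partner with value $0$.

If $g'$ is unfrozen, this follows from (F). Otherwise the parent is frozen, and $\sigma_g$ and $\sigma_{g'}$ belong to one solution. Each variable at the other end of the wire that received value $0$ since $g'$ froze is not freed by $\sigma_{g'}$. Its partner is therefore freed by $\sigma_g$. Fewer than $r$ variables with origin $g'$ had value $0$ when $g'$ froze. So at most $3r$ ports of $A_g$ at this terminal are not freed.

The new solution agrees with the state of $c$. If $c$ watches a port of a wide terminal of $g$, that port was open and is put in $A_g$. If $c$ watches the narrow port, its status has not changed. If $c$ is a center, it has only one idle state. Thus (P1) and (P2) hold.

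*Clauses.* If a port of a leaf has value $1$, the leaf is frozen. By (P1) and (P3), its ports with value $1$ fit its state. So no leaf clause is falsified.

Finally, suppose that $x$ is queried while its partner $x'$ has value $0$. Let $g$ be the origin of $x$. If $g$ is unfrozen, then $x$ is open. If $x'$ received its value before $g$ last froze, then $x\in A_g$ by construction. Otherwise $x'$ received its value while both origins were frozen, with states from one solution. Then $x'$ was not freed, so $\sigma_g$ frees $x$. In every case the answer is $1$. ∎

A *moment* is the start of the play or the end of a step 1 or step 4. Put
$$\gamma=\frac{\lambda r}{4\log(2h)}.$$
Our assumptions on $r$ and $h$ give $4\lambda\le\gamma\le r$. The first case of the next proof is the classical argument for pebbling trees [14]. The second case accounts for witnesses at different depths.

**Lemma 11.** *Let $g$ be a gate of height $j$. If $w(g)<r$ at a moment $\tau_0$ and $g$ is frozen at a later moment $\tau_1$, then $w(g)\ge\gamma j$ at some moment in $(\tau_0,\tau_1]$.*

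*Proof.* We use induction on $j$, the case $j=0$ being trivial. By (F), $g$ is unfrozen at $\tau_0$, so we may assume that it freezes at $\tau_1$.

*Case 1: two children are frozen at $\tau_1$.* For each of them, take the last moment before $\tau_1$ at which its weight was less than $r$. Both moments are at least $\tau_0$. Apply the induction hypothesis to the child with the later moment. It reaches weight $\gamma(j-1)$ while the other child has weight at least $r\ge\gamma$.

*Case 2: at least $2r$ children are touched at $\tau_1$.* Fewer than $r$ children were touched at $\tau_0$. Choose children $c_1,\dots,c_r$ that are touched at $\tau_1$ but not at $\tau_0$. Let $t_i$ be the last moment before $\tau_1$ at which $c_i$ is untouched, and number the children so that $t_1\le\dots\le t_r$.

Let $j-d_i$ be the greatest height of a node in the subtree of $c_i$ that is marked during $(t_i,\tau_1]$. Then $1\le d_i\le h$. Throughout this interval the path from $c_i$ to a marked node contains at least $d_i$ gates, so $w(c_i)\ge\lambda d_i$.

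We claim that $w(c_i)\ge\gamma(j-d_i-1)$ at some moment of the interval. This is trivial if $d_i=j$. Otherwise a node of height $j-d_i$ was marked by an answer $0$. The origin of that variable has height $j-d_i-1$. It had weight zero at $t_i$ and was frozen when the answer was given, so the induction hypothesis proves the claim.

Write $s_i=d_1+\dots+d_i$. At the moment given by the claim,
$$w(g)\ge\gamma(j-d_i-1)+\lambda s_{i-1}\ge\gamma j-2\gamma d_i+\lambda s_{i-1}.$$
We are done if $d_i\le\eta s_{i-1}$ for some $i$, where $\eta=\lambda/(2\gamma)=2\log(2h)/r\le1$. If there is no such $i$, then
$$s_r>(1+\eta)^{r/2}s_{r/2}\ge2^{\eta r/2}\cdot\frac r2=rh.$$
This contradicts $d_i\le h$. ∎

**Corollary 12.** *Every strategy for $G$, played against the adversary, reaches a record of weight at least $\gamma h/2$.*

*Proof.* By Lemma 10, the adversary must resign. Lemma 11 then gives a moment of weight at least $\gamma h$. The temporary mark accounts for at most $\lambda h+r\le2\lambda h\le\gamma h/2$ of this weight. ∎

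## 5 From Weight to Length

We hide $G$ among many copies of its subtrees and reveal it by a random restriction [3]. Selecting the relevant part of a formula through additional variables is the idea of relativization [2, 8]. Here we apply it at every level of $T$.

The root of $T$ has one *copy*. For each copy $\hat g$ of a node $g$ and each child $c$ of $g$, create $2^{\lambda_c}$ copies of $c$ below $\hat g$. Also create a *pointer* of $\lambda_c$ Boolean variables that selects one of them. Each copy $\hat g$ has an *activity* variable $a_{\hat g}$.

For each copy $\hat g$ and each clause $x\vee x'$ owned by $g$, create two *versions*, indexed by $b\in\{0,1\}$. Each version $q$ has a *guard* variable $y_q$. It also has a variable $x_{\hat\ell,b}$ for every copy $\hat\ell$ of the leaf of $x$ below $\hat g$, and likewise for $x'$. Let $X_q$ be the set of these last variables.The formula $F_{r,h}$ has the following clauses.

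1. The root is active. Any other copy is active exactly when its parent is active and the pointer selects it. These conditions are encoded without further variables.
2. For the two versions $q,q'$ of a clause at $\hat g$, the clause $\bar a_{\hat g}\vee y_q\vee y_{q'}$.
3. For each version $q$, the *long clause* $\bar y_q\vee\bigvee_{z\in X_q}z$.
4. For each $x_{\hat\ell,b}\in X_q$, the clause $\bar y_q\vee\bar x_{\hat\ell,b}\vee a_{\hat\ell}$.
5. For each copy $\hat\ell$ of a leaf, each clause $\bigvee_{x\in A}\bar x$ of that leaf, and each map $b:A\to\{0,1\}$, the clause $\bigvee_{x\in A}(\bar x_{\hat\ell,b(x)}\vee\bar y_{q(x)})$. Here $q(x)$ is the version containing $x_{\hat\ell,b(x)}$.

**Lemma 13.** *$F_{r,h}$ is unsatisfiable and has size $r^{O(h)}$ and incidence treewidth $O(r)$.*

*Proof.* Under a satisfying assignment, every node has exactly one active copy. Let $\hat\ell$ be the active copy of the leaf of $x$. Make $x$ true if, for some $b$, both $x_{\hat\ell,b}$ and its guard are true. Clauses 2–4 imply the binary clauses of $G$, and clauses 5 imply its leaf clauses. This contradicts Lemma 9.

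A node has $O(r)$ children, so there are at most $O(r^2)^{h+1}2^r$ copies. Each accounts for $2^{O(r)}$ literal occurrences, if we charge the variables $x_{\hat\ell,b}$ in long clauses to $\hat\ell$. Since $h\ge r$, the size is $r^{O(h)}$.

For the treewidth, order the children of a gate with the centers first, followed by $H_j,K_{1,j},K_{2,j}$ for $j=1,\dots,M$. Only $O(1)$ wires end at or pass over any one child.

The *base set* of a copy $\hat g$ contains $a_{\hat g}$. For each port of $g$, it also contains the two guards and two long clauses for that port's binary clause, taken at the copy of its owner above $\hat g$. Base sets have size $O(r)$.

A leaf copy gets one bag, consisting of its base set and its variables $x_{\hat\ell,b}$. Any other copy $\hat g$ gets a path with one bag for each child $c$, in the order above. This bag contains the base set of $\hat g$ and the pointer for $c$. It also contains the guards and long clauses at $\hat g$ of all wires that end at or pass over $c$. For each copy $\hat c$, attach a duplicate of this bag with $a_{\hat c}$ added. The duplicate contains the base set of $\hat c$, and we attach the first bag of $\hat c$ to it.

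The bags containing any one vertex are connected, and each long clause shares a bag with each of its variables. Every other clause has all its variables in one bag, so it can be added in a pendant duplicate of that bag. All bags have size $O(r)$. ∎

Define a random restriction $\rho$ as follows.

- Choose all pointers uniformly and independently, and set the activity variables accordingly.
- At each active copy, choose one version of every clause uniformly and independently, and set its guard to $1$. Set all other guards to $0$.
- If $y_q=0$, set the variables of $X_q$ by independent fair coins.
- If $y_q=1$, set the variables of $X_q$ at inactive leaf copies to $0$.

Exactly one variable remains for each variable of $G$, and we identify the two. Every clause of $F_{r,h}$ is either satisfied by $\rho$ or becomes a clause of $G$. For a record $\alpha$ of $F_{r,h}$, let $\alpha|_\rho$ be its part on the remaining variables.

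**Lemma 14.** *For every record $\alpha$ and every $W$, the probability that $\alpha$ is consistent with $\rho$ and $\alpha|_\rho$ has weight at least $W$ is at most $2^{-W/4}$.*

*Proof.* An *entry* is a value that $\alpha$ gives to a variable $x_{\hat\ell,b}$. Place each $1$-entry at $\hat\ell$, and each $0$-entry at the copy to which its version belongs. An entry is *exposed* if its place is inactive, or if it is a $0$-entry whose guard is false. Let $E$ be the number of exposed entries.

Condition on the pointers and guards. Each exposed entry either contradicts $\rho$ or concerns a variable set by a fair coin. Hence $\alpha$ is consistent with $\rho$ with probability at most $2^{-E}$.

Let $w'$ be the sum of $\lambda_g$ over the active copies of gates $g$ whose subtrees contain an entry, plus twice the number of versions with a true guard and a $0$-entry. The weight of $\alpha|_\rho$ is at most $w'$. It therefore suffices to prove
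$$\mathbb E\big[2^{w'/4-E}\big]\le1.$$

For a copy $\hat g$, count only the contributions to $w'$ and $E$ from its subtree, and omit the term $\lambda_g$. We prove by induction that the corresponding expectation is at most $1$, given that $\hat g$ is active. For a leaf it equals $1$. Otherwise it is a product of independent factors, one for each clause owned by $g$ and one for each child of $g$.

The factor of a clause is $1$ if neither version has a $0$-entry. It is at most $\frac12(\sqrt2+\frac12)<1$ if exactly one version has a $0$-entry, and at most $\sqrt2/2$ if both do.

Consider a child with $B\ge4$ copies below $\hat g$, of which $m$ have an entry in their subtrees. Its factor is $1$ if $m=0$. Otherwise each unselected copy with an entry contributes at least one to $E$. By induction, the factor is at most
$$\frac mB\,B^{1/4}\,2^{-(m-1)}+2^{-m}\le B^{-3/4}+\frac12<1.$$
The statement for the root is the required inequality. ∎

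*Proof of Theorem 7.* Lemma 13 gives the bounds on size and treewidth. Take a strategy for $F_{r,h}$ with $S$ nodes. For any $\rho$, answering the queries to restricted variables according to $\rho$ leaves a strategy for $G$.

By Corollary 12, for every $\rho$ some record $\alpha$ is consistent with $\rho$ and has $\alpha|_\rho$ of weight at least $\gamma h/2$. Lemma 14 and the union bound give $1\le S\,2^{-\gamma h/8}$. Hence
$$S\ge2^{\gamma h/8}=r^{\,rh/(32\log(2h))}.\qquad∎$$

**Theorem 15.**

*(a) If $L(n,k)\le f(k)\,n^a$ for a constant $a$ and all $n$ and $k$, then $f(k)\ge2^{2^{\Omega(k)}}$.*

*(b) For $1\le k\le(\log n)^{1/5}$, we have $L(n,k)=n^{\Theta(1+k/\log\log n)}$.*

*(c) $L(n,k(n))$ is polynomially bounded if and only if $k(n)=O(\log\log n)$.*

*Proof.* For large $k$, let $r$ be the largest power of two with $Cr\le k$.

(a) Put $\delta=1/(64(aC+1))$ and $h=2^{\lfloor\delta r\rfloor}$. For large $k$ we have $r\le h$ and $\log(2h)\le2\delta r\le r/16$. Theorem 7 gives $f(k)\,r^{aCh}\ge r^{(aC+1)h}$. Thus $f(k)\ge r^h\ge2^{2^{\Omega(k)}}$.

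(b) The upper bound is part of Theorem 4. If $k\le64C\log\log n$, the lower bound $n^{\Omega(1)}$ follows from a contradictory chain of implications. Otherwise $r\ge32\log\log n$, and we put $h=\lfloor\log n/(C\log r)\rfloor$. For large $n$, the assumptions of Theorem 7 hold. Its formula has size at most $n$, while $r^h=n^{\Omega(1)}$ and $\log(2h)=O(\log\log n)$. This gives length $n^{\Omega(k/\log\log n)}$.

(c) This follows from (b), because $L(n,k)$ is nondecreasing in $k$. ∎

## 6 Concluding Notes

Incidence treewidth guarantees resolution proofs of almost linear length, with a double-exponential factor that cannot be avoided. Since the hard formulas are propositional, this factor is also necessary in Theorem 6. No solver whose runs translate into resolution with polynomial overhead can match the single-exponential running time of dynamic programming.

The lower bound also shows that the encoding of long clauses matters. Splitting clauses along a tree decomposition, using fresh variables, turns incidence treewidth $k$ into primal treewidth $O(k)$ [18]. The formulas $F_{r,r}$ therefore have polynomial refutations after splitting, whereas Theorem 7 shows that they have none before it.

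Our strategy may query a variable several times, so the existence of *regular* refutations of fixed-parameter length is not settled here. We also do not know whether $n^{1+\varepsilon}$ can be replaced by $n$. Finally, Theorem 6 takes the admissible ordering as part of its input, and we have not addressed how to compute one.
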